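\documentclass[11pt, reqno]{amsart}

\usepackage[top=3.75cm, bottom=3cm, left=3cm, right=3cm]{geometry}
\usepackage{amsmath, amsthm, amssymb, mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[mathscr]{eucal}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Db}{\mathrm{D^b}}
\newcommand{\Dperf}{\mathrm{D}_{\mathrm{perf}}}
\newcommand{\Dqc}{\mathrm{D}_{\mathrm{qc}}}
\newcommand{\Ktop}{\mathrm{K}^{\mathrm{top}}}
\newcommand{\Knum}{\mathrm{K}_{\mathrm{num}}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Hom}{Hom}
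\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}

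\title[Noncommutative abelian surfaces]{Stability conditions and moduli spaces on \\ noncommutative abelian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\cD$ be a connected $2$-Calabi--Yau semiorthogonal component of a smooth complex projective variety, with $\dim\HH^1(\cD)>2$.
We prove that if $\cD$ has a stability condition with proper moduli spaces, then it is a limit of derived categories of twisted abelian surfaces.
We deduce that its smooth projective moduli spaces of stable objects of primitive class have Albanese fibers of generalized Kummer type, so they give no new deformation class of hyperk\"ahler manifolds.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

By the work of Li~\cite{Li} and of Li, Liu, Liu, Macr\`i, Perry, Stellari, and Zhao~\cite{LLL}, every projective variety carries stability conditions with proper moduli spaces.
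For semiorthogonal components, the paper~\cite{LLL} leaves open even the question of when such stability conditions should be expected.
The components whose Serre functor is the shift by $2$ are of special interest.
Their moduli spaces are holomorphic symplectic, so an exotic component with a stability condition could produce a new hyperk\"ahler manifold.
This article approaches the question from the opposite end: for components which resemble an abelian surface, we show that a stability condition forces the category to be a deformation of a commutative one.

\subsection{Main result}

A \emph{CY2 category} is a smooth and proper $\CC$-linear category $\cD$ with Serre functor $[2]$.
It is \emph{connected} if $\HH^{<0}(\cD)=0$ and $\HH^0(\cD)=\CC$, and \emph{geometric} if it is an admissible subcategory of $\Db(X)$ for a smooth projective variety $X$ (see~\cite{Perry}).
The space $\HH^1$ has dimension $0$ for a K3 surface and dimension $4$ for an abelian surface.

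\begin{definition}
A \emph{noncommutative abelian surface} is a connected geometric CY2 category $\cD$ with $\dim\HH^1(\cD)>2$.
\end{definition}

The definition assumes no relation between $\cD$ and an actual abelian surface.

By a \emph{stability condition} we always mean a numerical stability condition \emph{over $\CC$}, in the sense of~\cite[Definition~21.15]{BLMNPS}; this is the kind constructed in~\cite{LLL}.
Thus semistability is open in families, and the stacks of semistable objects of fixed class and phase have proper good moduli spaces.
For the relation with mass-Hom bounds, see~\cite{HLR,LLL}.

\begin{theorem}\label{thm:main}
Let $\cD$ be a noncommutative abelian surface which admits a stability condition.
Then there are an integral affine variety $B$, a point $0\in B(\CC)$, and a smooth and proper $B$-linear category $\cD_B$ with connected CY2 fibers, such that $\cD_0\simeq\cD$ and the set
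\[
\left\{\, b\in B(\CC) \mid \cD_b\simeq\Db(A,\beta)\text{ for an abelian surface $A$ and a class }\beta\in\mathrm{Br}(A) \,\right\}
\]
is dense in the analytic topology.
\end{theorem}

\begin{remark}
Bayer, Perry, Pertusi, and Zhao construct families of CY2 categories by starting from an abelian surface and deforming its Kummer surface; see~\cite[Example~3.20]{Pertusi} for an account.
Theorem~\ref{thm:main} goes in the other direction: it starts from the category and finds the surface.
\end{remark}

\subsection{Moduli spaces}

For a class $\bv$ in $\cD$ we write $\bv^2=-\chi(\bv,\bv)$.
We call $\bv$ \emph{primitive} if it is so in the topological K-group $\Ktop_0(\cD)$ of~\cite{Blanc}, taken modulo torsion.

\begin{theorem}\label{thm:moduli}
Let $\sigma$ be a stability condition on a noncommutative abelian surface $\cD$.
Let $\bv$ be a primitive class with $\bv^2\geq 6$ for which every $\sigma$-semistable object is stable.
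Let $M$ be a projective connected component of $M_\sigma(\bv)$.
Then the Albanese variety of $M$ has dimension $4$, and the fibers of the Albanese map are hyperk\"ahler manifolds deformation equivalent to a generalized Kummer variety of dimension $\bv^2-2$.
\end{theorem}

For twisted abelian surfaces this is known (Theorem~\ref{thm:Yoshioka}), and we reduce to that case.
Note that we do not extend $\sigma$ to the fibers of $\cD_B$.

\subsection{Outline of the proof of the main theorem}

Let $G$ be the identity component of the group of autoequivalences of $\cD$.
We first show that $G$ is an abelian fourfold, and that the endofunctors of $\cD$ form a twisted derived category $\Db(G,\alpha)$, with composition given by convolution.
Commutators in $G$ define a unimodular symmetric form $q$ on $\rH_1(G,\ZZ)$.
For an abelian surface $A$, where $G=A\times\widehat A$, this picture comes from Mukai~\cite{Mukai} and Polishchuk~\cite{Polishchuk}.

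A stable object $U$ gives an algebra $\cT$ for convolution, whose category of modules is $\cD$.
It also gives a polarization $h$ of $G$, by the positivity lemma of Bayer and Macr\`i~\cite{BM}.
We deform $\cD$ by deforming these data.
Among the $16$ parameters of $G$, the convolution product survives at the cost of at most $10$ equations, the algebra at the cost of one, and the polarization at the cost of one more.
So $(G,q,h)$ moves with at least $4$ moduli.
This forces $G$ to be of Weil type and the family to be locally complete.
At a dense set of points, $G$ then contains an abelian surface which is isotropic for $q$.

At such a point we construct a bounded t-structure, by the method of Kuznetsov, Liu, and Perry~\cite{KLP}, and find in its heart a simple object fixed by that surface.
The orbit of this object is the surface $A$ of Theorem~\ref{thm:main}.

The idea of deforming a category through a monad is due to Markman and Mehrotra~\cite{MM}.
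For an abelian surface, the sheaf underlying $\cT$ and its deformations to abelian fourfolds of Weil type appear in Markman's work~\cite{MarkmanWeil}; see also O'Grady~\cite{OGrady}.

\subsection{Limits of the results}

Our results fall short of a classification of all CY2 categories.
We do not treat the case $\dim\HH^1(\cD)\leq 2$, which includes K3 categories.
We assume a stability condition instead of constructing one.
In Theorem~\ref{thm:moduli} we assume that $M$ is nonempty and projective; for twisted varieties, projectivity follows from a mass-Hom bound and the full support property by~\cite{NTT}.
Finally, we do not claim that all fibers of $\cD_B$ are geometric.

\subsection{Organization of the paper}

Section~\ref{sec:group} describes the endofunctors of $\cD$.
Section~\ref{sec:recognition} gives a criterion for $\cD$ to come from a twisted abelian surface.
Theorem~\ref{thm:main} is proved in Section~\ref{sec:deformation}, and Theorem~\ref{thm:moduli} in Section~\ref{sec:moduli}.

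\subsection{Conventions}

We work over $\CC$.
Categories are enhanced and idempotent complete, and functors are derived.
An object $E$ is \emph{simple} if $\Ext^{<0}(E,E)=0$ and $\Hom(E,E)=\CC$.
In a smooth and proper family of categories, the simple objects form a $\Gm$-gerbe over an algebraic space locally of finite type~\cite{TV}.

\section{The group of autoequivalences}\label{sec:group}

The goal of this section is Proposition~\ref{prop:End}, which identifies the endofunctors of a noncommutative abelian surface.
Stability conditions play no role here.

\subsection{Hochschild homology}

We use the following standard facts about a smooth and proper category $\cA$ (see~\cite{CW,AT,Perry}).
\begin{enumerate}[(H1)]
\item\label{H1} There are functorial maps $\tau\colon\Ext^i(E,E)\to\HH_{-i}(\cA)$.
If the Serre functor is $[d]$, then $\HH_*(\cA)$ is a free $\HH^*(\cA)$-module on one generator of degree $d$.
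Moreover, there is a perfect pairing $\HH_{-i}(\cA)\times\HH^{d-i}(\cA)\to\CC$ with $\langle\tau(\xi),\eta\rangle=\tr(\xi\circ\eta_E)$.
\item\label{H2} Let $\Theta\colon\cA\to\cA'$ be a functor.
If $\eta\in\HH^*(\cA)$ and $\eta'\in\HH^*(\cA')$ have the same image in $\Ext^*(\Theta,\Theta)$, then $\Theta_*$ intertwines their actions on Hochschild homology.
\item\label{H3} If $\cA$ is geometric, then $\HH_*(\cA)\cong(\Ktop_0(\cA)\oplus\Ktop_1(\cA))\otimes\CC$, compatibly with functors between geometric categories.
Complex conjugation exchanges $\HH_i$ and $\HH_{-i}$, and the Euler form on $\Ktop_0(\cA)$ modulo torsion is unimodular.
\end{enumerate}

Let $\cD$ be a connected CY2 category, and let $\cC\simeq\cD^{\op}\otimes\cD$ be its category of endofunctors.
Then $\cC$ is smooth, proper, and connected, with Serre functor $[4]$.
Since $\HH^*(\cD)=\Ext^*_{\cC}(\id,\id)$, the products
\begin{equation}\label{eq:pairing}
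\HH^i(\cD)\times\HH^{4-i}(\cD)\longrightarrow\HH^4(\cD)\cong\CC
\end{equation}
are perfect pairings.

\subsection{The commutator}

Let $\cG$ be the identity component of the group stack of autoequivalences of $\cD$.
It is a central extension by $\mathrm{B}\Gm$ of a connected algebraic group $G$ with $\Lie G=\HH^1(\cD)$ (see~\cite{TV}).
The universal autoequivalence $\bg$ is a twisted family over $G$.
For the appropriate class $\alpha\in\rH^2(G,\Gm)$, it defines an action of $\Dqc(G,\alpha)$ on $\Ind(\cD)$, where the product $*$ on $\Dqc(G,\alpha)$ is convolution on $\cG$.
We denote the action by $*$ as well, so that $\cO_g*E=gE$.

\begin{lemma}\label{lem:abelian}
If $\cD$ is geometric, then $G$ is an abelian variety.
\end{lemma}

\begin{proof}
Otherwise $G$ contains a subgroup $H$ isomorphic to $\mathbb{G}_a$ or $\Gm$.
The class $\alpha$ vanishes on the curve $H$, so $\bg|_H$ is a bounded coherent complex on $X\times X\times H$.
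Extend it to $X\times X\times\PP^1$ and project to $\cC\otimes\Db(\PP^1)$.
We obtain a functor $\Db(\PP^1)\to\cC$ which sends a skyscraper sheaf to $\id$, and a tangent vector to a nonzero class $\xi\in\Ext^1_{\cC}(\id,\id)$.
As $\HH_{-1}(\PP^1)=0$, we have $\tau(\xi)=0$.
But $\HH^*(\cC)\to\Ext^*_{\cC}(\id,\id)$ is surjective, so~\ref{H1} and~\eqref{eq:pairing} give $\xi=0$, a contradiction.
\end{proof}

Assume from now on that $G$ is an abelian variety.
The action is then a monoidal functor
\[
\Xi\colon\Db(G,\alpha)\longrightarrow\cC,\qquad K\longmapsto\RG(G,K\otimes\bg).
\]
The commutator of the central extension $\cG$ is a biextension $\cB$ of $G\times G$, characterized by $\bg_1\circ\bg_2\circ\bg_1^{-1}\cong\bg_2\otimes\cB$.
It defines a homomorphism $\lambda\colon G\to\widehat G$, $g\mapsto\cB|_{g\times G}$, and
\begin{equation}\label{eq:conjugation}
g\circ\Xi(K)\circ g^{-1}\cong\Xi(K\otimes\lambda(g)).
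\end{equation}
Exchanging the two factors inverts $\cB$.
Hence $c_1(\cB)\in\rH^1(G,\ZZ)^{\otimes 2}$ is a \emph{symmetric} bilinear form $q$ on $\rH_1(G,\ZZ)$.
It is invariant under the complex structure.

\begin{lemma}\label{lem:isogeny}
If $\cD$ is geometric, then $\lambda$ is an isogeny.
\end{lemma}

\begin{proof}
Choose an isogeny $G'\to G$ which kills $\alpha$.
The action gives a functor $\Theta\colon\Db(G')\otimes\cD\to\cD$, through which every class in $\HH_*(G')$ operates on $\HH_*(\cD)$.
For $\eta\in\HH^1(\cD)=\Ext^1_{G'}(\cO_0,\cO_0)$, the class $\tau(\eta)$ operates as $\eta$.
By~\ref{H3}, the conjugate class operates as the conjugate operator $\overline\eta$, which has degree $+1$.

Let $\xi\in\Lie(\ker\lambda)$.
Then $\xi$ commutes with $\Theta$, so by~\ref{H2} it commutes with each $\overline\eta$ up to sign.
Let $y$ generate $\HH_2(\cD)$.
Since $\HH_3(\cD)=0$, we have $\overline\eta y=0$, and therefore $\overline\eta(\xi y)=0$.
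Conjugating, we see that $\overline{\xi y}\in\HH_{-1}(\cD)\cong\HH^3(\cD)$ is killed by every $\eta\in\HH^1(\cD)$.
By~\eqref{eq:pairing} it vanishes, so $\xi=0$ by~\ref{H1}.
\end{proof}

\subsection{Endofunctors}

The following notion does not require geometricity.
We will need it for the fibers of $\cD_B$.

\begin{definition}
A connected CY2 category is \emph{of abelian type} if $G$ is an abelian fourfold and $\Xi$ is an equivalence.
\end{definition}

In this case $\lambda$ is an isomorphism, so $q$ is unimodular.
Indeed, if $\lambda(g)=0$, then conjugation by $g$ is the identity of $\cC$.
The K\"unneth formula gives $\Ext^*_{\cC}(\id,g)\neq0$, and hence $g=0$.

\begin{proposition}\label{prop:End}
A noncommutative abelian surface $\cD$ is of abelian type.
In particular, $\HH^*(\cD)=\bigwedge^*\HH^1(\cD)$.
\end{proposition}

\begin{proof}
Let $\cH\in\Db(G,\alpha)$ be the image of $\id$ under the right adjoint of $\Xi$, and put $n=\dim G$.
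Conjugation fixes $\id$, so on $G\times G$ we have $p_2^*\cH\otimes\cB\cong p_2^*\cH$.
By Lemma~\ref{lem:isogeny}, $p_{2*}\cB\cong\cO_{\ker\lambda}[-n]$.
Pushing forward, we find
\[
\cH\otimes\cO_{\ker\lambda}[-n]\cong\cH\otimes\RG(G,\cO_G).
\]
Thus $\cH$ is a summand of a complex on the finite reduced scheme $\ker\lambda$, so it is a sum of shifted skyscraper sheaves.
It follows that
\[
\Ext^*_{\cC}(g,\id)=\Ext^*(\cO_g,\cH)
\]
is a free module over $\Ext^*(\cO_g,\cO_g)=\bigwedge^*\Lie G$, for every $g\in G$.

Take $g=0$.
As $\HH^*(\cD)$ has top degree $4$, we get $n\leq4$.
If $n=3$, there would be a free generator in degree $1$, which is impossible since $\HH^1(\cD)=\Lie G$.
So $n=4$ and $\HH^*(\cD)=\bigwedge^*\Lie G$.

Suppose that $\Ext^*_{\cC}(g,\id)\neq0$.
Let $a$ be a free generator, of degree $k$, and let $\omega$ span $\Ext^4_{\cC}(g,g)$.
Since $a\omega\neq0$, Serre duality gives $a'\in\Ext^{-k}_{\cC}(\id,g)$ with $a'a\omega\neq0$.
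Then $a'a$ is a nonzero scalar, so $g\cong\id[k]$.
The powers of $g$ lie in the bounded family $G$, so $k=0$ and $g=0$.

By translation, $\Xi$ is bijective on the Ext groups between any two skyscraper sheaves.
These form a spanning class, so $\Xi$ is fully faithful~\cite[Theorem~2.3]{Bridgeland}.
It is an equivalence because a connected Calabi--Yau category has no nontrivial semiorthogonal decomposition.
\end{proof}

\section{Recognizing abelian surfaces}\label{sec:recognition}

Throughout this section $\cD$ is a category of abelian type.
In Section~\ref{subsec:orbits} we recover a surface from a simple object with a large stabilizer.
In Section~\ref{subsec:isotropic} we construct such an object from an isotropic subvariety of $G$.

\subsection{Orbits}\label{subsec:orbits}

For $E,F\in\cD$, let $F\boxtimes E^\vee\in\cC$ be the functor $\RHom(E,-)\otimes F$, and set
\[
\Phi_E(F)\coloneqq\Xi^{-1}(F\boxtimes E^\vee)[2].
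\]
By the Yoneda lemma and Serre duality, $\Phi_E$ is right adjoint to $K\mapsto K*E$.
In particular, the derived fiber of $\Phi_E(F)$ at $g$ is $\RHom(gE,F)[4]$, and its rank is $\chi(E,F)$.
The definition, \eqref{eq:conjugation}, and the K\"unneth formula give
\begin{gather}
\Phi_E(K*F)\cong K*\Phi_E(F),\qquad \Phi_E(F)*E\cong F\otimes\RHom(E,E)[2],\label{eq:Phi1}\\
\Phi_{gE}(gF)\cong\Phi_E(F)\otimes\lambda(g),\label{eq:Phi2}\\
\Ext^*(\Phi_E(F),\Phi_E(F))\cong\Ext^*(F,F)\otimes\Ext^*(E,E)^{\op}.\label{eq:Phi3}
\end{gather}
The adjunction and~\eqref{eq:Phi1} extend to $F\in\Ind(\cD)$ and $K\in\Dqc(G,\alpha)$.

\begin{lemma}\label{lem:point}
Let $P\in\cD$ be a simple object whose stabilizer in $G$ has positive dimension.
Then $\chi(P,P)=0$, the orbit of $P$ is an abelian surface $A$, and the twisted universal family on $A$ induces an equivalence $\Db(A,\beta)\simeq\cD$.
\end{lemma}

\begin{proof}
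Let $H$ be the identity component of the stabilizer, and let $Z$ be the support of $\Phi_P(P)$.
Then $Z$ contains $0$, is $H$-invariant by~\eqref{eq:Phi1}, and is connected by~\eqref{eq:Phi3}.

Let $\widetilde Z$ be a resolution of an irreducible component of $Z$.
Some cohomology sheaf of $\Phi_P(P)$ has an ordinary pullback to $\widetilde Z$ of rank $k>0$.
By~\eqref{eq:Phi2}, this pullback is unchanged by tensoring with $\lambda(g)$, for $g\in H$.
Taking determinants, we see that $\lambda(g)^{k}$ is trivial on $\widetilde Z$.
So $H\to\Pic^0(\widetilde Z)$ is zero, and dually $\widetilde Z$ maps to a fiber of the surjection $G\to\widehat H$ induced by $\lambda$.
Therefore
\begin{equation}\label{eq:support}
\dim H\leq\dim\widetilde Z\leq 4-\dim H.
\end{equation}

In particular $Z\neq G$, so $\chi(P,P)=0$ and $\dim\Ext^1(P,P)=2$.
As $\Lie H$ is the kernel of $\HH^1(\cD)\to\Ext^1(P,P)$, we get $\dim H\geq2$.
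Now~\eqref{eq:support} shows that $\dim H=2$ and $Z=H$.

Hence the objects parameterized by $A=G/H$ are pairwise orthogonal.
The induced map $\Ext^*(\cO_0,\cO_0)\to\Ext^*(P,P)$ is bijective in degrees $0$ and $1$, and thus in degree $2$ by Serre duality.
We conclude as in the proof of Proposition~\ref{prop:End}.
\end{proof}

\begin{remark}\label{rmk:dichotomy}
A simple object $U$ of class $\bv$ has $\dim\Ext^1(U,U)=\bv^2+2$.
If $\bv^2\leq0$, its stabilizer has positive dimension.
So either $\bv^2=0$ and Lemma~\ref{lem:point} applies to $U$, or $\bv^2>0$ and $U$ has finite stabilizer.
\end{remark}

\subsection{Isotropic subvarieties}\label{subsec:isotropic}

Consider the following condition on a simple object $U$:
\begin{equation}\label{eq:amplitude}
\Ext^{>2}(gU,U)=0\ \text{ for all } g\in G,\qquad \Ext^2(gU,U)=0\ \text{ for some } g\in G.
\end{equation}
The proof of the next lemma adapts an idea from~\cite{KLP}: when the heart is noetherian, right t-amplitude $\leq1$ is enough to induce a t-structure.

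\begin{lemma}\label{lem:tstructure}
If $U$ satisfies~\eqref{eq:amplitude}, then $\cD$ has a bounded t-structure preserved by every $g\in G$.
\end{lemma}

\begin{proof}
Write $\Phi=\Phi_U$.
By~\eqref{eq:amplitude}, $\Phi(U)$ lies in degrees $\leq-2$, and the support of $\cH^{-2}(\Phi(U))$ has dimension at most $3$.
Hence
\begin{equation}\label{eq:one}
\Phi(K*U)=K*\Phi(U)\in\Dqc^{\leq0}\qquad\text{for all } K\in\Dqc^{\leq-1}.
\end{equation}
The subcategory $\Phi^{-1}(\Dqc^{\leq0})\subset\Ind(\cD)$ is presentable and closed under colimits and extensions.
It is therefore the connective part of a t-structure~\cite[Proposition~1.4.4.11]{HA}, which is $G$-invariant by~\eqref{eq:Phi1}.

Let $F\in\cD$, and let $F'\to F\to F''$ be its truncation triangle, with $F'$ connective.
By~\eqref{eq:one} and adjunction, $\Phi(F'')\in\Dqc^{\geq0}$.
So the map $\cH^i(\Phi F')\to\cH^i(\Phi F)$ is bijective for $i<0$ and injective for $i=0$.
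Thus $\Phi(F')$ is bounded and coherent.
By~\eqref{eq:Phi1}, $F'$ is a summand of $\Phi(F')*U$, so $F'\in\cD$.
This shows that the t-structure restricts to $\cD$.
It is bounded, because $F'=F$ if $\Phi(F)\in\Dqc^{\leq0}$, and $F'=0$ if $\Phi(F)\in\Dqc^{\geq1}$.
\end{proof}

\begin{proposition}\label{prop:recognition}
Assume that $\cD$ contains a simple object satisfying~\eqref{eq:amplitude}, and that $G$ contains an abelian surface $H$ on which $q$ vanishes.
Then $\cD\simeq\Db(A,\beta)$ for a twisted abelian surface $(A,\beta)$.
\end{proposition}

\begin{proof}
Call an object $F$ \emph{invariant} if $gF\cong F$ for all $g\in H(\CC)$.
We first construct a nonzero invariant object.
Let $H'\to H$ be an isogeny killing $\alpha$, and regard $\bg$ as an untwisted family on $H'$.
Then $\bg_1\circ\bg_2\cong m^*\bg\otimes\cN$, where $m$ is the addition and $\cN$ is a line bundle on $H'\times H'$ which is trivial on the two axes.
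Since $q$ vanishes on $H$, the commutator is trivial there, so $\cN$ is symmetric.
Hence $\cN\cong m^*L\otimes p_1^*L^{-1}\otimes p_2^*L^{-1}$ for a line bundle $L$ on $H'$.
Replacing $\bg$ by $\bg\otimes L$, we may assume that $\cN$ is trivial.
The functor $\Pi=\RG(H',\bg)$ then satisfies $g\circ\Pi\cong\Pi$ for all $g\in H$.
It is the image under $\Xi$ of a nonzero sheaf, so it takes some nonzero value, and this value is invariant.

The cohomology objects of an invariant object, for the t-structure of Lemma~\ref{lem:tstructure}, are invariant.
Among the nonzero invariant objects of the heart, choose $P$ with $\dim\End(P)$ minimal.
The divisible group $H(\CC)$ fixes the isomorphism class of each indecomposable summand of $P$.
So $P$ is indecomposable and $\End(P)$ is local.

Suppose that the radical of $\End(P)$ is nonzero, and let $\mathfrak r$ be its last nonzero power.
Inner automorphisms act trivially on $\mathfrak r$, so $H(\CC)$ acts linearly on $\mathfrak r$.
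This group is commutative, hence has a common eigenvector $u\in\mathfrak r$.
The image $I$ of $u$ in the heart is then nonzero and invariant.
Composition with $P\twoheadrightarrow I$ and $I\hookrightarrow P$ embeds $\End(I)$ in the radical of $\End(P)$.
This contradicts minimality.

So $P$ is simple, and Lemma~\ref{lem:point} applies.
\end{proof}

\section{Deformations}\label{sec:deformation}

In this section we prove Theorem~\ref{thm:main}.
If some stable object has square zero, then $\cD$ is itself the derived category of a twisted abelian surface by Remark~\ref{rmk:dichotomy}, and we may take $B$ to be a point.
We can therefore work in the following situation.

\begin{setup}\label{setup}
$\cD$ is a noncommutative abelian surface with a stability condition $\sigma$, and $U$ is a $\sigma$-stable object of class $\bv$ with $\bv^2>0$.
We write $\Phi=\Phi_U$, $\cT=\Phi(U)$, and $r=\chi(U,U)\neq0$.
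\end{setup}

\subsection{The polarization}

The stability condition enters the proof of Theorem~\ref{thm:main} only through the object $U$ and the next lemma.

\begin{lemma}\label{lem:polarization}
The object $U$ satisfies~\eqref{eq:amplitude}.
Moreover, there is a class $y\in\mathrm K_0(\cD)$ with $\chi(\bv,y)=0$ such that $h=c_1(\Phi(y))$ is ample on $G$.
\end{lemma}

Note that $\Phi(y)$ has rank zero, so its determinant is an untwisted line bundle.

\begin{proof}
We first check that $G$ preserves the slicing.
Let $\cM$ be the stack of semistable objects of a given class and phase.
The set of pairs $(g,E)\in G\times\cM$ with $gE\notin\cM$ is closed.
Since $\cM$ is universally closed, the set of $g$ with $g\cM\subset\cM$ is open.
It is a submonoid of the connected group $G$, so it equals $G$.

Thus all the objects $gU$ are stable of the same phase.
The stabilizer of $U$ is finite by Remark~\ref{rmk:dichotomy}, so Serre duality gives~\eqref{eq:amplitude}.

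After a small deformation of $\sigma$ which keeps $U$ stable~\cite[Theorem~22.2]{BLMNPS}, we may assume that the central charge $Z$ is rational.
Write $\operatorname{Im}(Z(-)/Z(\bv))=\chi(-,y)$ with $y\in\Knum(\cD)_\QQ$.
Then $\chi(\bv,y)=0$, and up to sign $c_1(\Phi(y))$ is the Bayer--Macr\`i class of the family $\{gU\}$.
The orbit map is finite, so this class has positive degree on every curve (\cite{BM} and~\cite[Theorem~21.25]{BLMNPS}).
A strictly nef rational class on an abelian variety is ample.
We replace $y$ by a suitable multiple.
\end{proof}

\subsection{Formal deformations}

The object $\cT$ is the internal endomorphism algebra of $U$ in $(\Db(G,\alpha),*)$.
By~\eqref{eq:Phi1} the functor $\Phi$ is conservative, so the Barr--Beck theorem identifies $\Ind(\cD)$ with the category of right $\cT$-modules in $\Dqc(G,\alpha)$.

Consequently, $\cT$-bimodules are the continuous endofunctors of $\Ind(\cD)$ which are linear over $\Dqc(G,\alpha)\simeq\Ind(\cC)$.
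Now $\Ind(\cC)$ is the category of all continuous endofunctors of $\Ind(\cD)$.
By Morita theory, the functors linear over it are given by tensoring with a complex of vector spaces.
Using~\eqref{eq:Phi1}, we get
\begin{equation}\label{eq:bimodules}
\{\cT\text{-bimodules}\}\simeq\Dqc(\CC),\qquad \cT\mapsto\CC,\qquad \cT*\cT\mapsto\RHom(U,U)[2].
\end{equation}

Let $\Lambda=\CC[[t_1,\dots,t_{16}]]$ be the base of the universal formal deformation of the abelian variety $G$.

\begin{proposition}\label{prop:formal}
There is a complete noetherian local domain $R$ over $\Lambda$, with residue field $\CC$, such that:
\begin{enumerate}[{\rm(1)}]
\item the image of $\Lambda\to R$ has dimension at least $4$;
\item the central extension $\cG$, the algebra $\cT$, and the polarization $h$ lift to the formal abelian scheme over $R$.
\end{enumerate}
\end{proposition}

\begin{proof}
Recall that a deformation functor over $\Lambda$ with tangent space of dimension $e$ and obstruction space of dimension $o$ has a hull which is a quotient of $\Lambda[[s_1,\dots,s_e]]$ by at most $o$ equations.
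We lift the three structures in turn.

\medskip\noindent\textbf{Step 1.} \emph{Lifting $\cG$ takes at most $10$ equations.}

Central extensions of $G$ by $\mathrm B\Gm$ are classified by pointed maps $\mathrm BG\to\mathrm B^3\Gm$.
Across a small extension of the base, the obstruction to lifting lies in $\rH^4(\mathrm BG,\cO)$, and $\rH^3(\mathrm BG,\cO)$ acts transitively on the isomorphism classes of lifts.
Since $\rH^*(G,\cO_G)$ is the exterior Hopf algebra on $\rH^1(G,\cO_G)$, the bar spectral sequence gives
\[
\rH^*(\mathrm BG,\cO)\cong\Sym^*\rH^1(G,\cO_G),
\]
with generators in degree $2$.
So $\rH^3=0$ and $\dim\rH^4=10$.
We obtain a lift over a quotient $R_0$ of $\Lambda$ by at most $10$ equations.
It deforms the monoidal category $(\Db(G,\alpha),*)$.

\medskip\noindent\textbf{Step 2.} \emph{Lifting $\cT$ takes $e=\dim\Ext^1(U,U)$ new variables and at most one equation.}

As for an ordinary associative algebra, the deformations of $\cT$ are controlled by the part $C^{\geq1}$ of the Hochschild complex with columns $C^k=\RHom(\cT^{*k},\cT)$.
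The tangent space is $\rH^2(C^{\geq1})$, and obstructions lie in $\rH^3(C^{\geq1})$.
The full complex computes the endomorphisms of $\cT$ as a bimodule, which are $\CC$ by~\eqref{eq:bimodules}.
Its column $C^0$ is $\RHom(U,U)$.
Hence
\[
\rH^2(C^{\geq1})\cong\Ext^1(U,U),\qquad \rH^3(C^{\geq1})\cong\Ext^2(U,U)\cong\CC.
\]
So $\cT$ lifts over a quotient $R_1$ of $R_0[[s_1,\dots,s_e]]$ by at most one equation.

The determinant of the lift trivializes the $r$-th power of the lifted gerbe.
This gerbe therefore comes from a $\mu_{|r|}$-gerbe, and it is killed by an isogeny.
We use such an isogeny to define Chern characters of twisted complexes.

\medskip\noindent\textbf{Step 3.} \emph{Lifting $h$ takes at most one equation.}

Let $\cE$ be the twisted complex on $G\times G$ whose restriction to $G\times\{g\}$ is $\cO_g*\cT=\Phi(gU)$.
It lifts over $R_1$, because it is built from $\cG$ and $\cT$.
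Let $\{y_i\}$ be a basis of $(\Ktop_0(\cD)\oplus\Ktop_1(\cD))_\QQ$, and write the class of the family $\{gU\}$ as $\sum y_i\otimes b_i$, with $b_i\in\rH^*(G,\QQ)$.
Pairing this class with an element $z$ gives $\ch\Phi(z)$, up to duality.
Since $\Phi(z)*U=rz$, the $b_i$ are linearly independent.
Consider
\[
\kappa=\ch(\cE)\cdot p_1^*e^{-c_1(\cT)/r}=\sum_i\left(\ch\Phi(y_i)\cdot e^{-c_1(\cT)/r}\right)\otimes b_i.
\]
Its component in $\rH^2(G)\otimes\rH^*(G)$ defines a morphism of Hodge structures of weight $2$
\[
\gamma\colon N\longrightarrow\rH^2(G,\QQ),
\]
where $N$ is a sum of Tate twists of the spaces $\rH^{2j}(G,\QQ)^\vee$.
By the independence of the $b_i$, the image $W$ of $\gamma$ consists of the degree $2$ parts of the classes $\ch\Phi(z)\cdot e^{-c_1(\cT)/r}$, for $z\in\Ktop_0(\cD)_\QQ$.
In particular $h\in W$, and $\dim W^{0,2}\leq\dim\HH_{-2}(\cD)=1$.

Trivialize de Rham cohomology over $R_1$ by the Gauss--Manin connection.
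Since $\cE$ and $\cT$ lift, $\gamma\otimes R_1$ respects the Hodge filtrations.
The map $W\otimes R_1\to\rH^2_{\mathrm{dR}}/F^1$ therefore factors through
\[
Q=(W\otimes R_1)/\gamma(F^1(N\otimes R_1)).
\]
By strictness of morphisms of Hodge structures, the closed fiber of $Q$ is $W^{0,2}$.
So $Q$ is generated by one element $\omega$.
As $h$ has type $(1,1)$, its image is $t\omega$ for some $t$ in the maximal ideal.
Over $R_1/(t)$ the class $h$ stays in $F^1$, so the polarization lifts.

\medskip
Let $R$ be the quotient of $R_1/(t)$ by a minimal prime of maximal dimension.
Then
\[
\dim R\geq16-10+e-1-1=4+e.
\]
If $\Lambda'$ is the image of $\Lambda$, then $R$ is a quotient of $\Lambda'[[s_1,\dots,s_e]]$.
Hence $\dim\Lambda'\geq4$.
\end{proof}

\subsection{Algebraization}

\begin{proposition}\label{prop:family}
There are an integral affine variety $B$, a point $0\in B(\CC)$, a smooth and proper $B$-linear category $\cD_B$, an object $U_B\in\cD_B$, and a polarized abelian scheme $G_B\to B$ with a torsion gerbe $\alpha_B$ and an equivalence $\Xi_B$ from $\Dperf(G_B,\alpha_B)$ to the endofunctors of $\cD_B$, such that:
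\begin{enumerate}[{\rm(1)}]
\item the fiber over $0$ is $(\cD,U,G,h,\alpha,\Xi)$;
\item for every $b\in B(\CC)$, the category $\cD_b$ is of abelian type with group $G_b$ and equivalence $\Xi_b$, and $U_b$ is a simple object satisfying~\eqref{eq:amplitude};
\item the image of $B$ in the moduli space of polarized abelian fourfolds has dimension at least $4$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $R$ be as in Proposition~\ref{prop:formal}.
The formal abelian scheme is polarized and its gerbe is torsion.
By Grothendieck's existence theorem, they algebraize to a pair $(G_R,\alpha_R)$, and $\cC_R=\Dperf(G_R,\alpha_R)$ is the limit of the corresponding categories over the artinian quotients of $R$.
So $\cC_R$ has a convolution product and an algebra $\cT_R$.
The commutator algebraizes as well, and $\lambda_R$ is an isomorphism.

Let $\cD_R$ be the thick subcategory of right $\cT_R$-modules generated by the free modules $K*\cT_R$, and let $U_R=\cT_R\in\cD_R$.
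If $K$ generates $\cC_R$, then $K*\cT_R$ generates $\cD_R$, and its endomorphism algebra $\RHom(K,K*\cT_R)$ is perfect over $R$.
So $\cD_R$ is proper over $R$, with closed fiber $\cD$.

We claim that $\cD_R$ is smooth.
By~\eqref{eq:bimodules}, the multiplication $\cT*\cT\to\cT$ has a bimodule section.
The obstructions to lifting a bimodule map $\cT\to\cT*\cT$ lie in $\Ext^3(U,U)=0$.
So the section lifts to a bimodule map over $R$.
Its composite with multiplication is invertible by Nakayama's lemma.
Hence the identity of $\cD_R$ is a retract of the composite of the forgetful and free functors.
The kernel of this composite is the image of the diagonal of the smooth category $\cC_R$ under $\cC_R^{\op}\otimes\cC_R\to\cD_R^{\op}\otimes\cD_R$, so it is compact.
This proves the claim.

Left convolution gives a monoidal functor $\Xi_R$ from $\cC_R$ to the endofunctors of $\cD_R$.
Both categories are smooth and proper, and $\Xi_R$ is an equivalence on the closed fiber.
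It is therefore an equivalence, by Nakayama's lemma applied to the unit and counit of the adjunction.
The Serre functor of $\cD_R$, shifted by $-2$, corresponds to a deformation of $\cO_0$, hence to a section $g$ of $G_R$.
It commutes with every family of autoequivalences, so $\lambda_R(g)=0$ and $g=0$.
Thus the Serre functor is $[2]$.

By~\cite{Toen}, $\cD_R$ is defined over a finitely generated subalgebra of $R$.
The remaining data consist of $G_R$, its polarization, gerbe, and commutator, the object $U_R$, the kernel $\bg$ of $\Xi_R$, and finitely many isomorphisms.
These isomorphisms express that $\Xi_R$ is an equivalence, that the Serre functor is $[2]$, that $\bg$ is the identity along the zero section, and that $\bg_1\circ\bg_2$ agrees with $m^*\bg$ up to a twisted line bundle.
All of this descends after enlarging the subalgebra.
Let $B$ be its spectrum, and let $0$ be the image of the closed point.

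For $b\in B(\CC)$ we have $\HH^*(\cD_b)=\Ext^*_{G_b}(\cO_0,\cO_0)$.
So $\cD_b$ is connected, and the injective homomorphism from $G_b$ to its group of autoequivalences is onto the identity component.
Simplicity and~\eqref{eq:amplitude} are open conditions, since $G_B$ is proper and flat over $B$.
Thus (2) holds after shrinking $B$.
Finally, (3) follows from Proposition~\ref{prop:formal}(1).
\end{proof}

\subsection{Proof of the main theorem}

Let $V=\rH_1(G,\QQ)$, with its symmetric form $q$ and its alternating form $h$.
Let $\Omega$ be the space of complex structures $J$ on $V_\RR$ which preserve both forms and for which $h(x,Jx)$ is positive definite.
The forms $q$ and $h$ are flat over $B$, so $G_B$ has local period maps to $\Omega$.
By Proposition~\ref{prop:family}(3), these have generic rank at least $4$.

\begin{lemma}\label{lem:Weil}
The space $\Omega$ has dimension $4$.
The complex structures which preserve a rational $q$-isotropic subspace of dimension $4$ are dense in $\Omega$.
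\end{lemma}

\begin{proof}
Define $\varphi\in\mathrm{GL}(V)$ by $h(x,x')=q(\varphi x,x')$.
It is skew-adjoint for $q$ and $h$, and it commutes with every $J\in\Omega$.
So it is skew-adjoint for a positive definite form, and $V_\RR=\bigoplus V_j$ with $\varphi^2=-d_j$ on $V_j$, for distinct $d_j>0$.
Give $V_j$ the complex structure $I_j=\varphi/\sqrt{d_j}$.
Then $h(x,I_jx')$ is the real part of a Hermitian form, of some signature $(a_j,b_j)$, and $\sum(a_j+b_j)=4$.
A point $J\in\Omega$ amounts to a maximal positive subspace in each $V_j$, namely the subspace where $J=I_j$.
Hence
\[
4\leq\dim\Omega=\sum a_jb_j\leq4.
\]
Equality forces a single summand, of signature $(2,2)$.
In other words, $\varphi^2=-d$ and $G$ is of Weil type.
The automorphism group $\mathbf U$ of $(V,q,h)$ is a rational form of $\mathrm U(2,2)$, and $\mathbf U(\RR)$ acts transitively on $\Omega$.
Since $\mathbf U(\QQ)$ is dense in $\mathbf U(\RR)$, it remains to find one complex structure of the required kind.

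The form $q$ is unimodular of signature $(4,4)$, hence split over $\QQ$.
So rational points are dense in the real Grassmannian of maximal isotropic subspaces.
Some real maximal isotropic subspace $L$ satisfies $L\cap\varphi L=0$: take the real span of a basis in which the Hermitian form has a purely imaginary matrix.
Hence some rational $L$ does.
Then $V=L\oplus\varphi L$, and the summands are $h$-orthogonal because $L$ is $q$-isotropic.
Choose a complex structure on $L_\RR$ which is polarized by $h|_L$, and extend it so that it commutes with $\varphi$.
As $h(\varphi x,\varphi x')=d\,h(x,x')$, the result lies in $\Omega$, and it preserves $L_\RR$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take the family of Proposition~\ref{prop:family}.
By Lemma~\ref{lem:Weil}, its period map is a submersion on a dense open subset of $B(\CC)$.
By the same lemma, $G_b$ contains a $q$-isotropic abelian surface for a dense set of points $b$.
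Proposition~\ref{prop:recognition} applies to $\cD_b$ at each of them.
\end{proof}

\section{Moduli spaces}\label{sec:moduli}

In this section we prove Theorem~\ref{thm:moduli}.
In Section~\ref{subsec:deformM} we carry $M$ to a nearby twisted abelian surface, as a space of simple objects.
In Section~\ref{subsec:birational} we determine its birational type there.

Fix $M$ as in the theorem and an object $U\in M$.
Then we are in Setup~\ref{setup}, and we use the family of Proposition~\ref{prop:family}.

\subsection{Deforming the moduli space}\label{subsec:deformM}

Let $\mathfrak M\to B$ be the algebraic space of simple objects in the fibers of $\cD_B$.
It contains $M$ as an open subspace of the fiber over $0$.

\begin{lemma}\label{lem:smooth}
The morphism $\mathfrak M\to B$ is smooth along $M$.
\end{lemma}

\begin{proof}
Let $E\in M$.
We first show that
\begin{equation}\label{eq:trace}
\tr\circ\,\Phi\colon\Ext^2(E,E)\longrightarrow\rH^2(G,\cO_G)
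\end{equation}
is injective.
Since $\chi(U,U)\neq0$, we have $\tau(\id_U)\neq0$.
By~\ref{H1} and Proposition~\ref{prop:End}, there are $\xi,\xi'\in\HH^1(\cD)$ with $\xi_U\xi'_U\neq0$.
Differentiating~\eqref{eq:Phi2} shows that $d\lambda(\xi)\in\rH^1(G,\cO_G)$ acts on $\Phi(E)$ as $\xi_E\otimes1\pm1\otimes\xi_U$, in terms of~\eqref{eq:Phi3}.
For $0\neq o\in\Ext^2(E,E)$ we get
\[
\Phi(o)\cdot d\lambda(\xi)\cdot d\lambda(\xi')=\pm\, o\otimes\xi_U\xi'_U\neq0 .
\]
This class lies in $\Ext^4(\Phi E,\Phi E)$, on which the trace is injective because $\Phi(E)$ is simple.
Hence $\tr\Phi(o)\neq0$.

Now let $S'\to S$ be a small extension of artinian local $\cO_{B,0}$-algebras, and let $E_S$ be a deformation of $E$.
The map~\eqref{eq:trace} takes the obstruction to lifting $E_S$ to the obstruction to lifting $\det\Phi_{U_S}(E_S)$ (see~\cite{LO}).
The twisted line bundle $\det\Phi_{U_S}(U_S)$ lifts, since $U_B$ is defined over $B$.
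The ratio of the two determinants is an ordinary line bundle on $G_S$.
It is algebraically trivial on the closed fiber because $M$ is connected, so it lifts by smoothness of $\Pic^0$.
Thus $E_S$ lifts.
\end{proof}

\begin{proposition}\label{prop:Mb}
Over an analytic neighborhood of $0$ in $B$ there is a smooth proper family of projective manifolds $M_b$, with $M_0=M$, such that:
\begin{enumerate}[{\rm(1)}]
\item $M_b$ is birational to a smooth irreducible open subspace of $\mathfrak M_b$, whose objects have the class $\bv_b$ of $U_b$;
\item $h^{1,0}(M_b)\leq4$;
\item if $\cD_b\simeq\Db(A,\beta)$, then $\bv_b$ is primitive.
\end{enumerate}
\end{proposition}

\begin{proof}
Distinct objects of $M$ have no nonzero morphisms between them.
By semicontinuity, they have disjoint neighborhoods in $\mathfrak M^{\mathrm{an}}$.
As $M$ is compact, it has a Hausdorff neighborhood.
By Lemma~\ref{lem:smooth}, a smaller neighborhood is smooth and proper over a neighborhood of $0$.
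For $b$ near $0$, the fiber $M_b$ is connected and K\"ahler, and it contains $U_b$.

Let $N$ be a smooth affine open subset of the irreducible component of $\mathfrak M_b$ which contains $M_b$.
After a finite cover, the universal family on $N$ is untwisted and extends to a compactification.
The graph of the identification of $M_b\cap N$ with its image in $N$ is Zariski open in the locus where the two families admit a nonzero morphism.
Its closure is therefore analytic.
So $M_b$ is bimeromorphic to $N$.
Being K\"ahler and Moishezon, it is projective.
This proves (1).

For (2) we may take $b=0$.
By Markman's formula~\cite{MarkmanDiagonal}, the class of the diagonal of $M$ is the Chern class of degree $\dim M$ of the shifted universal Ext complex.
The proof uses only that distinct points of $M$ have extensions in degree $1$ alone, and that the Kodaira--Spencer map is bijective; for twisted families see~\cite{Bulles}.
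It follows that $\rH^*(M,\QQ)$ is generated by the K\"unneth components of the normalized Chern character of the universal family.
So $\rH^1(M,\QQ)$ is a quotient of $\Ktop_1(\cD)_\QQ$, which has dimension $8$ by Proposition~\ref{prop:End}.

For (3), suppose that $\bv_b$ is divisible by $k>1$.
Then so is the class of $\Phi_{U_b}(U_b)$ in $\Ktop_0(G_b,\alpha_b)$.
These twisted K-groups form a local system~\cite{Moulinos}, so the class of $U\boxtimes U^\vee$ is divisible by $k$ in $\Ktop_0(\cC)$.
But by~\ref{H3} there is a class $z$ with $\chi(\bv,z)=1$, and then $\chi(U\boxtimes U^\vee,z\boxtimes z^\vee)=1$.
This is a contradiction.
\end{proof}

\subsection{Simple objects on a twisted abelian surface}\label{subsec:birational}

Let $(A,\beta)$ be a twisted abelian surface.
Fix a very general stability condition $\sigma'$ on $\Db(A,\beta)$ among those described in~\cite{HMS}.
Then the stable factors of any $\sigma'$-semistable object have proportional classes.

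\begin{theorem}[{\cite{Yoshioka}, \cite{MYY}, \cite[Appendix~A]{DMMN}}]\label{thm:Yoshioka}
If $\bv$ is primitive and $\bv^2\geq6$, then $M_{\sigma'}(\bv)$ is a connected projective manifold with trivial canonical bundle.
Its Albanese variety has dimension $4$, and its Albanese fibers are hyperk\"ahler manifolds of generalized Kummer type.
\end{theorem}

\begin{proposition}\label{prop:birational}
Let $\bv$ be a primitive class on $(A,\beta)$ with $\bv^2\geq6$.
Let $N$ be a smooth irreducible open subspace of the space of simple objects of class $\bv$.
Assume that a smooth projective model of $N$ has $h^{1,0}\leq4$.
Then $N$ is birational either to $M_{\sigma'}(\bv)$, or to $A'\times\mathrm{Hilb}^{\bv^2/2}(A'')$ for abelian surfaces $A'$ and $A''$.
\end{proposition}

\begin{proof}
If a general object of $N$ is $\sigma'$-semistable, then it is stable, and the first alternative holds.
Otherwise, after shrinking $N$, the objects $E\in N$ have a relative Harder--Narasimhan filtration, with factors $E_1,\dots,E_k$ of decreasing phase and $k\geq2$.

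We claim that passing to the factors gives an isomorphism on first-order deformations:
\begin{equation}\label{eq:factors}
T_EN=\Ext^1(E,E)\xrightarrow{\ \sim\ }\bigoplus_i\Ext^1(E_i,E_i).
\end{equation}
Let $F^0$ be the complex of filtered endomorphisms of $E$, and let $F^1$ be the fiber of the map $F^0\to\bigoplus\RHom(E_i,E_i)$.
The cone of $F^0\to\RHom(E,E)$ is built from the complexes $\RHom(E_i,E_j)$ with $i<j$, so it lies in degrees $\geq1$.
Dually, $F^1$ lies in degrees $\leq1$.
Hence $\rH^1(F^0)\to\Ext^1(E,E)$ is injective.
It is also surjective, because the filtration deforms along $N$.
The map~\eqref{eq:factors} is then surjective, and its kernel is the image of $\rH^1(F^1)$.
This image is orthogonal to $\rH^1(F^0)=\Ext^1(E,E)$ for the trace pairing, so it is zero.
This proves the claim.

Next we attach to each factor a morphism $\delta_i$ from $N$ to an abelian variety.
By Remark~\ref{rmk:dichotomy} there are two cases.
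\begin{enumerate}[(i)]
\item If $\chi(E_i,E_i)<0$, set $\delta_i(E)=\det\Phi_{E_i}(E_i)$.
This takes values in a torsor under an abelian fourfold.
By~\eqref{eq:Phi2}, translating $E_i$ by $g$ changes the value by $\chi(E_i,E_i)\lambda(g)$.
\item If $\chi(E_i,E_i)=0$, apply Lemma~\ref{lem:point} to a stable factor of $E_i$, of class $w_i$.
Its orbit is an abelian surface $A_i$ whose points form a spanning class.
A stable object of the same phase outside this orbit would be orthogonal to all of them, so there is none.
Thus $E_i$ corresponds to a twisted sheaf of some finite length $k_i$ on $A_i$.
Let $\delta_i(E)\in A_i$ be the sum of its support cycle.
\end{enumerate}
In both cases, $d\delta_i$ factors through a surjection from $\Ext^1(E_i,E_i)$.
By~\eqref{eq:factors}, the morphism $(\delta_1,\dots,\delta_k)$ is dominant.
Our bound on $h^{1,0}$ forces $k=2$, with both factors of type (ii).

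By~\eqref{eq:factors} again, $N$ is smooth over the product of the two stacks of finite length sheaves.
These stacks are irreducible, so for general $E$ each $E_i$ is a sum of $k_i$ distinct points.
Put $c=-\chi(w_1,w_2)$, so that $\bv^2=2ck_1k_2$ and $c\geq1$.
Comparing dimensions in~\eqref{eq:factors} gives
\[
ck_1k_2+1=k_1+k_2.
\]
So $c=1$ and one of the $k_i$ equals $1$.
The map $N\to\Sym^{k_1}A_1\times\Sym^{k_2}A_2$ is dominant and generically finite.
A general fiber is the image of an open subset of $\Ext^1(E_2,E_1)$, so it is irreducible.
Hence the map is birational, and the second alternative holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:moduli}]
By the proof of Theorem~\ref{thm:main}, there are points $b$ arbitrarily close to $0$ with $\cD_b\simeq\Db(A,\beta)$.
Fix one.
By Propositions~\ref{prop:Mb} and~\ref{prop:birational} and Theorem~\ref{thm:Yoshioka}, $M_b$ is birational to a projective manifold whose Albanese variety has dimension $4$ and whose Albanese fibers are of generalized Kummer type.

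Serre duality makes $M$ holomorphic symplectic, so $M$ and its small deformations have trivial canonical bundle.
Their Albanese maps are therefore smooth fibrations with connected fibers, and these fibers form a smooth family.
The Albanese fiber of $M_b$ is a projective manifold with trivial canonical bundle which is birational to a hyperk\"ahler manifold of generalized Kummer type.
The birational map is an isomorphism in codimension one, so this fiber is hyperk\"ahler.
By Huybrechts' theorem~\cite[Theorem~4.6]{Huybrechts}, it is of generalized Kummer type.
The same then holds for the Albanese fibers of $M$.
\end{proof}

\end{document}
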